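# The isomorphism and direct factor problems for commutative modular group algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a field of characteristic $p$, and let $G$ be an abelian group whose torsion subgroup is a $p$-group. We prove that $FG$ determines $G$ up to isomorphism, and that $G$ is a direct factor of the group $V(FG)$ of normalized units. There is no restriction on cardinality, length or torsion-free rank. For a perfect field $k$ and an abelian $p$-group $T$, we also determine exactly when $V(kT)/T$ is totally projective. This always holds over algebraically closed fields, and it can fail over finite fields.

## 1. Introduction

Fix a prime $p$ and a field $F$ of characteristic $p$. An abelian group is *$p$-mixed* if its torsion subgroup is a $p$-group. Write $V(FG)$ for the group of units of augmentation $1$ in $FG$. Two long-standing problems concern abelian $p$-groups $G$ and, more generally, $p$-mixed groups.

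* **Isomorphism problem.** Does an isomorphism of $F$-algebras $FG\cong FH$ imply $G\cong H$?
* **Direct factor problem.** Is $G$ a direct factor of $V(FG)$?

### Previous results

The isomorphism problem was solved for finite abelian $p$-groups by Deskins [De] and for countable ones by Berman [Be]. Berman–Mollov [BM] and May [M1] showed that $FG$ determines the Ulm invariants. May solved the problem for totally projective $p$-groups and for $p$-local Warfield groups [M2, M3]. The direct factor problem was solved for $p$-groups of cardinality at most $\aleph_1$ by May [M4] and Hill–Ullery [HU1].

Further special classes are treated in [HU2, GM2, M5, M6, MMN], and the most recent work I know of is May's [M7, M8]. Margolis's survey [Mar, §3], which cites [M8], records the general isomorphism problem for infinite abelian groups as open.

The usual approach to the direct factor problem for a $p$-group $T$ has been to try to prove that $V(kT)/T$ is totally projective for perfect fields $k$; see [M4, HU1, M5, Da].

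### New results

A *group basis* of $FG$ is a subgroup of $V(FG)$ that is an $F$-basis of $FG$.

**Theorem A.** *Let $F$ be any field of characteristic $p$, let $G$ be any $p$-mixed abelian group, and let $H$ be a group basis of $FG$. Then there is a subgroup $C$ such that*
$$V(FG)=G\times C=H\times C .$$
*In particular, $G$ is a direct factor of $V(FG)$, and every group whose group algebra is $F$-isomorphic to $FG$ is isomorphic to $G$.*

This settles both problems. The next theorem shows that the usual approach cannot work over all perfect fields. Put $\wp(a)=a^p-a$.

**Theorem B.** *Let $k$ be a perfect field of characteristic $p$ and $T$ an abelian $p$-group. Then $V(kT)/T$ is totally projective if and only if $\wp(k)=k$ or $T$ has balanced-projective dimension at most $1$.*

Fuchs and Hill [FH] proved that there are $p$-groups of cardinality $\aleph_2$ and balanced-projective dimension $2$. For such a group $T$, the quotient $V(kT)/T$ is therefore not totally projective for any finite field $k$ of characteristic $p$.

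**Corollary C.** *Let $\Omega$ be a commutative ring in which $p$ is not a unit, and let $G,H$ be arbitrary abelian groups with $\Omega G\cong\Omega H$ as $\Omega$-algebras. Then $G/G_{p'}\cong H/H_{p'}$, where the subscript denotes prime-to-$p$ torsion. In particular, the $p$-components of $G$ and $H$ are isomorphic.*

### Method and credit

We start from the method of Jacoby and Loth [JL], which goes back to Kaplansky–Mackey and Warfield. They extend height-preserving maps between nice subgroups back and forth, one step of index $p$ at a time. They handle elements of infinite order by passing to suitable $p$-power multiples.

Our groups need not be classifiable, so we apply this method to their *complements*. The back-and-forth argument builds a common complement (§3), and the passage to $p$-power multiples is used in §7.

The idea of attacking the isomorphism problem through joint complements is May's [M7]; related cancellation theorems are in [Cr, GM1]. I have not had access to the texts of [M5–M8], and versions of some auxiliary statements, particularly Theorem 3.1, may appear there. No result of those papers is used.

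The totally projective groups that the argument needs come from the Oliver–Taylor integral logarithm [O, Chapter 6] and from Artin–Hasse exponentials. The factorization in §6 is modelled on the one used for the Contou-Carrère symbol [CC].

## 2. Preliminaries

All groups from now on are abelian. An *index* is an ordinal or $\infty$. The subgroups $p^\alpha A$ are defined as usual, and $p^\infty A=\bigcap_\alpha p^\alpha A$, which is $p$-divisible. In multiplicative notation we write $A^{(\alpha)}$. The $p$-height of $a$ is $|a|$. Put
$$U_\alpha A=(p^\alpha A)[p]/(p^{\alpha+1}A)[p],\qquad U_\infty A=(p^\infty A)[p].$$

An embedding is *isotype* if it preserves $p$-heights. It then induces injections on all the $U_\alpha$. A subgroup is *nice* if each of its cosets contains an element of maximal height. A finite extension of a nice subgroup is nice. A short exact sequence of $p$-groups is *balanced* if it stays exact after applying $p^\alpha$, for every ordinal $\alpha$.

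We allow totally projective $p$-groups to have a divisible part. By theorems of Nunke, Hill and Crawley–Hales [F, §§81–83], each of the following is equivalent to total projectivity of a $p$-group $P$:

1. $P$ is simply presented.
2. $P$ is projective with respect to balanced exact sequences of $p$-groups.
3. $P$ has a family of nice subgroups that contains $0$, is closed under arbitrary sums, and has a countable member containing any given countable subset of $P$.

These results are stated in [F] for reduced groups and extend at once to groups with a divisible part. The class is closed under direct sums and summands. Balanced-projective dimension is projective dimension relative to balanced sequences.

Throughout, $k$ is a perfect field of characteristic $p$, $W$ is its ring of Witt vectors, and $\sigma$ is the Frobenius automorphism of $W$. On a group ring over $W$ or $W[1/p]$, put
$$\Phi\Big(\sum w_g g\Big)=\sum\sigma(w_g)g^p .$$
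This is a ring endomorphism, and over $W$ it satisfies $\Phi(u)\equiv u^p\pmod p$.

Suppose a group $\Lambda$ has no $p$-torsion. Lifting a basis of $\Lambda/p\Lambda$ gives a map $B\to\Lambda$ from a free group that is bijective modulo every $p^n$. Hence, naturally in $p$-groups $M$,
$$\Lambda\otimes M\cong\bigoplus_\kappa M,\qquad \kappa=\dim_{\mathbb F_p}\Lambda/p\Lambda. \tag{2.1}$$

A *tree* is a set $Y$ with a point $*$ and a map $f:Y\to Y$ fixing $*$, such that every element reaches $*$ under iteration of $f$. Put $Y_0=Y$ and $Y_{\alpha+1}=f(Y_\alpha)$, and take intersections at limit ordinals. Let $P(Y)$ be the abelian group $\bigoplus_{y\in Y}We_y$ modulo the relations
$$we_*=0,\qquad pw\,e_y=\sigma(w)e_{f(y)}\qquad(w\in W,\ y\in Y).$$

**Lemma 2.1.** *$P(Y)$ is a totally projective $p$-group, and $P(Y_\alpha)$ maps isomorphically onto $p^\alpha P(Y)$.*

*Proof.* Let $P_0$ be the simply presented $p$-group with generators $e_y$ and relations $e_*=0$, $pe_y=e_{f(y)}$. Its elements have unique expressions $\sum_{y\ne *}c_ye_y$ with $0\le c_y<p$ [F, §83]. The subgroup generated by an $f$-stable subset consists of the expressions supported on that subset. By induction, $p^\alpha P_0$ consists of the expressions supported on $Y_\alpha$.

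Let $n(y)$ be the least $n$ with $f^n(y)=*$. The map $w\otimes e_y\mapsto\sigma^{-n(y)}(w)e_y$ matches the defining relations, so it is an isomorphism $W\otimes P_0\to P(Y)$. Now apply (2.1). ∎

## 3. Common complements by back-and-forth

**Theorem 3.1.** *Let $G_1,G_2$ be direct summands of a group $A$ such that the quotients $P_i=A/G_i$ are totally projective $p$-groups. Suppose that, for every index $\alpha$, the subspaces $U_\alpha G_1$ and $U_\alpha G_2$ have a common complement $C_\alpha$ in $U_\alpha A$. Then $G_1$ and $G_2$ have a common complement in $A$.*

*Proof.* The projections $\pi_i:A\to P_i$ split, so they induce isomorphisms $C_\alpha\to U_\alpha P_i$.

For a subgroup $S\le A$ and an ordinal $\alpha$, let $U_\alpha(S,A)\le U_\alpha A$ consist of the classes $[y]$ with
$$y\in(p^\alpha A)[p]\cap(S+p^{\alpha+1}A).$$
Put $U_\infty(S,A)=S\cap U_\infty A$. Call $S$ *good* if

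* (a) both $\pi_1$ and $\pi_2$ are injective and height-preserving on $S$, with heights computed in $A$ and $P_i$;
* (b) $U_\alpha(S,A)\subseteq C_\alpha$ for every index $\alpha$.

The zero subgroup is good, and so is the union of a chain of good subgroups. It suffices to find a good subgroup that maps onto both $P_i$.

**Step 1.** *If $S$ is good and $\alpha$ is an ordinal, then $U_\alpha(S,A)$ maps onto $U_\alpha(\pi_iS,P_i)$.*

Let $y=\pi_is+z\in(p^\alpha P_i)[p]$, with $s\in S$ and $z\in p^{\alpha+1}P_i$. By (a), $|s|\ge\alpha$ and $|ps|\ge\alpha+2$. Write $ps=pa$ with $a\in p^{\alpha+1}A$. Then $[s-a]\in U_\alpha(S,A)$ maps to $[y]$.

**Step 2.** *Suppose $S$ is good, $\pi_1S$ is nice, $x\in P_1\setminus\pi_1S$, and $px\in\pi_1S$. Then $S$ has a good extension $S'$ of index $p$ with $x\in\pi_1S'$.*

We adapt [JL, Theorem 4.2]. Replace $x$ by an element of maximal height $\alpha$ in its coset. If $\alpha$ is an ordinal, choose this element with $|px|>\alpha+1$ if that is possible. Let $s\in S$ satisfy $\pi_1s=px$, so that $|s|=|px|$.

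Choose $v_0\in p^\alpha A$ with $pv_0=s$; this choice is refined in the cases below. Then $x-\pi_1v_0\in(p^\alpha P_1)[p]$. Choose
$$w\in(p^\alpha A)[p]\quad\text{with}\quad [w]\in C_\alpha,\quad \pi_1w=x-\pi_1v_0 .$$
To do so, lift the class of $x-\pi_1v_0$ to $C_\alpha$, and correct a representative using a splitting of $\pi_1$.

Put $v=v_0+w$ and $S'=S+\langle v\rangle$. Then $pv=s$, $\pi_1v=x$, and $\pi_1$ is injective on $S'$. Every element of $S'\setminus S$ is a prime-to-$p$ multiple of some $v+t$ with $t\in S$.

When $\alpha$ is an ordinal, it is enough to prove

* (i) $|\pi_2(v+t)|\le\alpha$ for all $t\in S$;
* (ii) $U_\alpha(S',A)\subseteq C_\alpha$.

Indeed, (i) and the choice of $x$ give
$$|v+t|=|\pi_1(v+t)|=|\pi_2(v+t)|=\min(\alpha,|t|),$$
which proves (a). For $\beta\ne\alpha$ we have $U_\beta(S',A)=U_\beta(S,A)$. This holds for $\beta<\alpha$ because $v\in p^{\beta+1}A$, and for $\beta>\alpha$ because $S'\cap p^\beta A\subseteq S$.

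*Case 1: $\alpha$ is an ordinal and $|px|=\alpha+1$.* By the choice of $x$, no $t\in S$ satisfies
$$|v+t|\ge\alpha\quad\text{and}\quad|p(v+t)|>\alpha+1. \tag{3.1}$$
Suppose (i) fails for $t$. Then $|t|=|\pi_2t|\ge\alpha$. Since $p(v+t)\in S$, we also have $|p(v+t)|=|p\pi_2(v+t)|>\alpha+1$. This gives (3.1), a contradiction.

Likewise, if $v+t$ were congruent modulo $p^{\alpha+1}A$ to an element of $(p^\alpha A)[p]$, then (3.1) would hold. Thus $U_\alpha(S',A)=U_\alpha(S,A)$, proving (ii).

*Case 2: $\alpha$ is an ordinal and $|px|>\alpha+1$.* Choose $v_0\in p^{\alpha+1}A$. Then
$$U_\alpha(S',A)=U_\alpha(S,A)+\langle[w]\rangle,$$
proving (ii). If (i) fails, then $[\pi_2w]\in U_\alpha(\pi_2S,P_2)$. By Step 1 and injectivity of $C_\alpha\to U_\alpha P_2$, we get $[w]\in U_\alpha(S,A)$. Hence $x\in\pi_1S+p^{\alpha+1}P_1$, contradicting maximality of its height.

*Case 3: $\alpha=\infty$.* The elements $v+t$ and $\pi_i(v+t)$ all have height $|t|$, and $U_\beta(S',A)=U_\beta(S,A)$ for every ordinal $\beta$.

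If possible, choose $v_0\in S\cap p^\infty A$. Then $U_\infty(S',A)=U_\infty(S,A)+\langle w\rangle$. If this is impossible, no $v+t$ lies in $U_\infty A$, since $-t$ would be such a choice. Then $U_\infty(S',A)=U_\infty(S,A)$. So (b) holds either way.

The kernel of $\pi_2|_{S'}$ meets $S$ trivially, so it is killed by $p$. Its elements have height $\infty$. It therefore lies in $C_\infty$, and so is zero. This completes Step 2.

**Step 3.** Take families $\mathcal N_i$ of nice subgroups of $P_i$ as in §2. By Zorn's lemma, choose $S$ maximal among the good subgroups with $\pi_iS\in\mathcal N_i$ for both $i$. Suppose, say, that $x\in P_1\setminus\pi_1S$.

Finite extensions of $S$ have nice projections. Using Step 2 and its symmetric version repeatedly, we can enlarge any good finite extension of $S$ to another whose projection contains a prescribed element of $P_1$ or $P_2$.

Construct good finite extensions $S_1\subseteq S_2\subseteq\cdots$ of $S$, with $x\in\pi_1S_1$, as follows. At stage $n$, choose countable $M_{i,n}\in\mathcal N_i$ with $\pi_iS_n\subseteq\pi_iS+M_{i,n}$. By a diagonal enumeration, arrange that every element of every $M_{i,n}$ eventually lies in some $\pi_iS_m$.

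The union of the $S_n$ is good, and its projections are $\pi_iS+\sum_nM_{i,n}\in\mathcal N_i$. This contradicts maximality. ∎

## 4. Two group bases

Let $G$ be $p$-mixed with torsion subgroup $T$. Put $R=kG$, $V=V(kG)$ and $L=G/T$.

The kernel $N$ of $R\to kL$ is generated by the nilpotent elements $t-1$, $t\in T$. Since $L$ can be totally ordered, $kL$ is a domain with $V(kL)=L$. Hence $N$ is the nilradical of $R$ and $V=G(1+N)$. We obtain a homomorphism
$$\deg:V\to L$$
whose kernel is the $p$-group $1+N$.

Let $H$ be a group basis of $R$. Its torsion subgroup is $H\cap(1+N)$, so $H$ is $p$-mixed, and it defines the same augmentation as $G$. By symmetry $V=H(1+N)$, so $\deg$ identifies $H$ modulo torsion with $L$. Since $1+N$ is a $p$-group,
$$\text{every }h\in H\text{ satisfies }h^{p^n}\in G\cap H\text{ for some }n. \tag{4.1}$$

The following lemma refines the classical invariance of the Ulm invariants [BM, M1].

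**Lemma 4.1.** *For every index $\alpha$, the spaces $U_\alpha G$ and $U_\alpha H$ embed in $U_\alpha V$ and have a common complement there.*

*Proof.* Put $R_\alpha=k[G^{(\alpha)}]$. Since $k$ is perfect, $R_{\alpha+1}=\{r^p:r\in R_\alpha\}$, and at limits and at $\infty$ these rings are obtained by intersection. Hence $R_\alpha=k[H^{(\alpha)}]$ and $V^{(\alpha)}\subseteq R_\alpha$.

Let $I_\alpha$ be the augmentation ideal of $R_\alpha$, and put
$$J_\alpha=\{r\in R_\alpha:r^p=0\},\qquad M_\alpha=J_\alpha/(I_\alpha J_\alpha+J_{\alpha+1}).$$
Omit $J_{\alpha+1}$ when $\alpha=\infty$. These objects are the same for $G$ and $H$.

With $B=G^{(\alpha)}[p]$, the ideal $J_\alpha$ is generated by the augmentation ideal $I(kB)$. Since $R_\alpha$ is free over $kB$,
$$J_\alpha/I_\alpha J_\alpha\cong I(kB)/I(kB)^2\cong k\otimes B,$$
with $b-1$ corresponding to $1\otimes b$. Consequently the homomorphism
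$$\lambda:U_\alpha V\to M_\alpha,\qquad [u]\mapsto u-1,$$
induces an isomorphism $k\otimes U_\alpha G\cong M_\alpha$. The same holds for $H$. This proves the embedding assertion.

Put $D=U_\alpha G\cap U_\alpha H$. Then
$$\dim_{\mathbb F_p}U_\alpha G/D=\dim_kM_\alpha/k\lambda(D)=\dim_{\mathbb F_p}U_\alpha H/D .$$
Choose bases $(a_i)$ and $(b_i)$, with the same index set, for complements of $D$ in $U_\alpha G$ and $U_\alpha H$. The span of the $a_i-b_i$, together with a complement of $U_\alpha G+U_\alpha H$, is a common complement. ∎

## 5. Units for $p$-groups, and Theorem B

Regard a $p$-group $T$ as a tree with $*=1$ and $f(t)=t^p$. If $I$ is the augmentation ideal of $WT$, then
$$P(T)=I/(p-\Phi)I,\qquad e_t=t-1 .$$

Put $\Lambda=W/(1-\sigma)W$. Apply the snake lemma to $1-\sigma$ acting on $0\to W\xrightarrow{p}W\to k\to0$. Since $W^\sigma\to k^\sigma=\mathbb F_p$ is onto, $\Lambda$ has no $p$-torsion and $\Lambda/p\Lambda=k/\wp(k)$.

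**Proposition 5.1.** *There is an exact sequence, natural in the $p$-group $T$,*
$$1\to T\to V(kT)\xrightarrow{\gamma}P(T)\xrightarrow{\omega}\Lambda\otimes T\to0, \tag{5.1}$$
*where $\omega(we_t)=w\otimes t$.*

*Proof.* All terms commute with directed colimits, so we may assume that $T$ is finite. Then $I^e\subseteq pI$ for some $e$. Thus $1+I$ is a group, and $\log:1+I\to I[1/p]$ converges and is a homomorphism. Define
$$\Gamma(u)=\Big(1-\frac\Phi p\Big)\log u=\frac1p\log\frac{u^p}{\Phi(u)} .$$

The series $p^{-1}\log(1+pZ)$ and its compositional inverse lie in $Z+Z^2\mathbb Z_p[[Z]]$, and both converge on $I$. Hence $\log:1+pI\to pI$ is bijective, also for $p=2$. Since $u^p/\Phi(u)\in1+pI$, we get
$$\Gamma(1+I)\subseteq I,\qquad \Gamma(1+pI)=(p-\Phi)I .$$
As $V(kT)=(1+I)/(1+pI)$, the map $\Gamma$ induces $\gamma$. It now suffices to prove exactness of
$$1\to T\to1+I\xrightarrow{\Gamma}I\xrightarrow{\omega}\Lambda\otimes T\to0, \tag{5.2}$$
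where $\omega$ is induced by $I/I^2\cong W\otimes T$. For finite $k$ this is Oliver's theorem [O, Chapter 6]. We give the argument for perfect $k$.

*The sequence is a complex.* The logarithm kills $T$. Choose generators $t_1,\dots,t_r$ of $T$, and map $W[[Z_1,\dots,Z_r]]$ onto $WT$ by $Z_i\mapsto t_i-1$. Lift $\Phi$ by $Z_i\mapsto(1+Z_i)^p-1$. The formula for $\Gamma$ lifts too. Modulo terms of degree at least two, it sends $1+\sum a_iZ_i$ to $\sum(a_i-\sigma a_i)Z_i$. Therefore $\omega\Gamma=0$.

*The sequence is exact.* We use induction on $|T|$, the trivial group being clear. Choose $z\in T$ of order $p$, and put $\tau=z-1$ and $\mathfrak a=\tau WT$. The complex (5.2) maps termwise onto the corresponding complex for $T/\langle z\rangle$. Since $\Phi(\mathfrak a)=0$, and by (2.1), the kernel complex is
$$1\to\langle z\rangle\to1+\mathfrak a\xrightarrow{\log}\mathfrak a\to k/\wp(k)\to0. \tag{5.3}$$
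Its last map sends $\tau y$ to the class of $\bar y$, the augmentation of $y$ modulo $p$. It remains to prove that (5.3) is exact.

The ring $O=WT/(1+z+\dots+z^{p-1})$ is a complete local ring with residue field $k$. It is an algebra over $\mathbb Z_p[\zeta_p]$, with $\zeta_p=z$. The element $\tau$ is not a zero divisor in $O$, and $\mathfrak a$ maps isomorphically onto $\tau O$. We have
$$\log(1+\tau x)=\tau\varphi(x),\qquad \varphi(Z)=\sum_{n\ge1}(-1)^{n-1}\frac{\tau^{n-1}}nZ^n .$$

The $n$th coefficient has $\tau$-adic valuation $n-1-(p-1)v_p(n)$. This is nonnegative, tends to infinity, and is zero only for $n=1,p$. Since $\tau^{p-1}/p\equiv-1\pmod\tau$,
$$\varphi(Z)\equiv Z-Z^p,\qquad\varphi'(Z)\equiv1\pmod\tau .$$
By Hensel's lemma, the solutions of $\varphi(x)=y$ in $O$ correspond bijectively to the solutions of $\bar x-\bar x^p=\bar y$ in $k$.

Thus the kernel of $\log$ in (5.3) has $p$ elements, so it equals $\langle z\rangle$. The image of $\log$ is $\{\tau y:\bar y\in\wp(k)\}$. This proves exactness. ∎

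**Proof of Theorem B.** The group $V(kT)$ consists of all elements of augmentation $1$. Since $k$ is perfect, induction gives $V(kT)^{(\alpha)}=V(kT^{(\alpha)})$.

By Lemma 2.1 and (2.1), applying $p^\alpha$ to (5.1) gives the sequence (5.1) for $T^{(\alpha)}$, which is exact. Put $K=\operatorname{im}\gamma\cong V(kT)/T$. Then
$$\gamma\big(V(kT)^{(\alpha)}\big)\subseteq p^\alpha K\subseteq K\cap p^\alpha P(T)=\gamma\big(V(kT)^{(\alpha)}\big).$$
Hence both sequences
$$1\to T\to V(kT)\to K\to0,\qquad 0\to K\to P(T)\to\bigoplus_\kappa T\to0 \tag{5.4}$$
are balanced, where $\kappa=\dim_{\mathbb F_p}k/\wp(k)$.

If $\kappa=0$, then $K=P(T)$ is totally projective. If $\kappa>0$, Schanuel's lemma shows that $K$ is totally projective exactly when $\bigoplus_\kappa T$ has balanced-projective dimension at most $1$. This is equivalent to the same condition on $T$. ∎

**Corollary 5.2.** *If $k$ is algebraically closed, then $V(kT)=T\times K_0$ with $K_0$ totally projective.*

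*Proof.* The first sequence in (5.4) is balanced and has totally projective quotient, so it splits. ∎

## 6. Retractions for mixed groups

From now on $k$ is algebraically closed, and we use the notation of §4. Fix a total order on the group $L$.

For a commutative ring $\Omega$, let $\Omega((G))$ be the ring of formal sums $\sum a_gg$ whose support lies in a finitely generated subgroup of $G$ and has well-ordered image in $L$. Each degree occurs only finitely often in such a support. A subscript $+$ or $-$ denotes the elements supported in strictly positive or strictly negative degrees.

Neumann's lemma [N] says that the semigroup generated by a well-ordered set of positive elements is well-ordered, and that each of its elements has only finitely many factorizations in that set. Therefore any element of $\Omega((G))_+$ can be substituted into any power series over $\Omega$. In particular, $1+\Omega((G))_+$ is a group.

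Put $\widehat R=k((G))$ and $\widehat N=N\widehat R$. Then $\widehat N$ is the kernel of the surjection $\widehat R\to k((L))$.

**Lemma 6.1.** *There are direct decompositions*
$$\widehat R^\times=(1+\widehat N_-)\times k^\times\times GV(kT)\times(1+\widehat R_+),$$
$$V=(1+N_-)\times GV(kT)\times(1+N_+).$$

*Proof.* A nonzero element of $k((L))$ is its lowest term times an element of $1+k((L))_+$. So, after dividing a unit of $\widehat R$ by elements of $k^\times$, $G$ and $1+\widehat R_+$, we may assume that it lies in $1+\mathfrak n$. Here $\mathfrak n=I(kT_0)\widehat R$ for some finite subgroup $T_0\le T$.

The ideal $\mathfrak n$ is nilpotent. Each power $\mathfrak n^j$ is closed under taking the negative, zero and positive degree parts $x_-,x_0,x_+$ of an element $x$. For $x\in\mathfrak n^j$,
$$\frac{1+x}{(1+x_-)(1+x_0)(1+x_+)}\in1+\mathfrak n^{2j},$$
and $1+x_0\in V(kT)$. Finitely many repetitions give the required factorization. The same argument inside $R$ applies to $V=G(1+N)$.

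For uniqueness, suppose $u_-\,a\,gu_0\,u_+=1$, with factors in the indicated groups, $g\in G$ and $u_0\in V(kT)$. Reduction modulo $\widehat N$ gives $a=1$ and $g\in T$. Then $u_-^{-1}=gu_0u_+$ has no terms of negative degree, so $u_-=1$. Comparing terms of degree zero gives $gu_0=1$, and hence $u_+=1$. ∎

Choose $K_0$ as in Corollary 5.2. Then $GV(kT)=G\times K_0$. We obtain a retraction
$$\rho_G:V\to G\quad\text{with kernel}\quad K_G=(1+N_-)\times K_0\times(1+N_+). \tag{6.1}$$
By Lemma 6.1, it extends to a homomorphism
$$\widehat\rho_G:k((G))^\times\to G\quad\text{that kills}\quad1+k((G))_+ . \tag{6.2}$$
Reversing the order on $L$, while keeping $K_0$, does not change $\rho_G$.

Apply the same construction to the group basis $H$. This gives a retraction $\rho_H:V\to H$ with kernel
$$K_H=(1+N^H_-)\times K_0^H\times(1+N^H_+).$$
Here $K_0^H$ is totally projective, and $N_\pm^H$ is defined using supports in the basis $H$.

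**Lemma 6.2.** *There is a ring homomorphism $\theta:k((H))\to k((G))$ that fixes $R$ and fixes every series supported in $G\cap H$.*

*Proof.* Let $H_0\le H$ be finitely generated. By (4.1), $H_1=H_0\cap G$ has finite index in $H_0$. Choose coset representatives $h_j$. Every element of $k((H_0))$ is uniquely of the form $\sum_jh_jy_j$ with $y_j\in k((H_1))$.

Evaluate this finite expression in $k((G))$. The resulting map is a ring homomorphism, because the multiplication table of the $h_j$ over $kH_1$ holds in $R$.

Write $h=\sum_gc_g(h)g$ in $R$. The coefficient of $g$ in the image of $\sum a_hh$ is the finite sum $\sum_ha_hc_g(h)$. This does not depend on the choices, so the maps for different $H_0$ are compatible. The formula also gives both asserted properties. ∎

## 7. Factoring through a totally projective group

By Theorem B one should not expect complements in unit groups to be totally projective automatically, and we make no such claim for $K_H$. The following weaker statement is enough.

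**Proposition 7.1.** *There are a totally projective $p$-group $P$, an isotype embedding $j:K_H\to P$, and a homomorphism $b:P\to G$ such that $bj=\rho_G|_{K_H}$.*

*Proof.* It suffices to treat the three factors of $K_H$ separately. For $K_0^H$, take the identity embedding. Reversing the order interchanges the other two factors and preserves $\rho_G$. So we need only treat $1+N_+^H$.

**Step 1. Exponentials.** Dwork's lemma [Dw] states that a series $f\in1+ZW[1/p][[Z]]$ has coefficients in $W$ if and only if $f^\sigma(Z^p)/f(Z)^p\in1+pZW[[Z]]$. For $w\in W$, it applies to
$$E_w(Z)=\exp\Big(\sum_{n\ge0}\sigma^n(w)Z^{p^n}/p^n\Big),$$
since the relevant quotient is $\exp(-pwZ)$. Thus $E_w\in1+wZ+Z^2W[[Z]]$. Differentiation gives
$$ZE_w'(Z)/E_w(Z)=\sum_{n\ge0}\sigma^n(w)Z^{p^n}. \tag{7.1}$$

For a finite sum $c=\sum w_hh\in(WH)_+$, put
$$\widetilde E(c)=\prod_hE_{w_h}(h)=\exp\Big(\sum_{n\ge0}p^{-n}\Phi^nc\Big)\in1+W((H))_+ .$$
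This is a homomorphism in $c$, and $\widetilde E((p-\Phi)c)=\exp(pc)\equiv1\pmod p$. Reduction modulo $p$ therefore gives a homomorphism
$$E:Q\to1+k((H))_+,\qquad Q=(WH)_+/(p-\Phi)(WH)_+ .$$

**Step 2. The map $E$ is injective.** Represent $0\ne q\in Q$ by a sum with as few terms as possible. Replace each term $p^nw\,h$, where $w$ is a unit, by the equivalent term $\sigma^n(w)h^{p^n}$. By minimality, the resulting group elements are distinct.

So $q=\sum w_hh$ with all coefficients units. The lowest-degree part of $E(q)-1$ is $\sum\bar w_hh$, summed over the $h$ of least degree. This is nonzero.

**Step 3. The image of $E$ contains $1+N_+^H$.** Lift $u\in1+N^H_+$ to $1+y$, with $y\in(WH)_+$. Since $u-1$ is nilpotent, $y^e\in p(WH)_+$ for some $e$. Hence $y^n/n\in p(WH)_+$ for all large $n$. In $W[1/p]((H))$ we may therefore write
$$\log(1+y)=\ell+pd,$$
where $\ell$ is a finite sum of positive-degree terms over $W[1/p]$, and $d\in W((H))_+$.

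The quotient $(1+y)^p/\Phi(1+y)$ lies in $1+pW((H))_+$. Thus
$$c:=\Big(1-\frac\Phi p\Big)\ell=\frac1p\log\frac{(1+y)^p}{\Phi(1+y)}-(p-\Phi)d$$
has coefficients in $W$. It is a finite sum, so $c\in(WH)_+$. Finally,
$$\widetilde E(c)=\exp\ell=(1+y)\exp(-pd),$$
which reduces to $u$ modulo $p$.

**Step 4. Passing to $p$-power multiples.** Let $H_+$ be the set of elements of $H$ of positive degree. Call $h,h'\in H_+$ *equivalent* if $h^{p^m}=h'^{\,p^n}$ for some $m,n\ge0$. By (4.1), we can choose a set $X$ of representatives for the equivalence classes with
$$X\subseteq G\cap H .$$

Let $Q_X$ be the image of $\bigoplus_{x\in X}Wx$ in $Q$. It contains every $wx^{p^n}$ with $w\in W$, $x\in X$ and $n\ge0$. Hence
$$P_+:=Q/Q_X=P(Y),$$
where the tree $Y$ is obtained from $H_+\cup\{*\}$, with the map $h\mapsto h^p$, by identifying all the $x^{p^n}$ with $*$.

By Lemma 2.1, $P_+$ is a totally projective $p$-group. Since $Y_\alpha\subseteq H^{(\alpha)}\cup\{*\}$, every element of $p^\alpha P_+$ has a representative supported in $H^{(\alpha)}$.

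For $x\in X$, the series $E(wx)$ is supported in $G\cap H$. So $\theta E(wx)\in1+k((G))_+$. By (6.2), the homomorphism $\widehat\rho_G\theta E:Q\to G$ kills $Q_X$, and it induces a map $b:P_+\to G$.

Using Steps 2 and 3, define
$$j:1+N_+^H\to P_+,\qquad j(u)=E^{-1}(u)+Q_X .$$
Then $bj(u)=\widehat\rho_G\theta(u)=\rho_G(u)$.

**Step 5. The map $j$ is an isotype embedding.** Every $\xi\in Q_X$ can be written as
$$\xi=\sum_{i=1}^rw_ix_i, \tag{7.2}$$
with $r\ge0$, units $w_i\in W$, and pairwise inequivalent $x_i\in H_+$. If $r>0$, the lowest-degree argument of Step 2 shows that $p^n\xi=\sum\sigma^n(w_i)x_i^{p^n}$ is nonzero for every $n$. So $Q_X$ has no $p$-torsion. Since $1+N_+^H$ is a $p$-group, $j$ is injective.

Now suppose $j(u)\in p^\alpha P_+$, with $\alpha$ an ordinal. Then
$$u=v\,E(\xi),\qquad v\in1+k((H^{(\alpha)}))_+,$$
with $\xi$ as in (7.2). We claim that every $x_i$ lies in $H^{(\alpha)}$.

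Otherwise, let $\beta<\alpha$ be the least height of an $x_i$ in $H$. Then $u$, $v$ and $E(\xi)$ are all supported in $H^{(\beta)}$. Choose a homomorphism $\chi:H^{(\beta)}\to\mathbb F_p$ that does not kill all the $x_i$. It kills $H^{(\beta+1)}$, and hence $H^{(\alpha)}$.

The derivation
$$\partial\Big(\sum a_hh\Big)=\sum\chi(h)a_hh$$
of $k((H^{(\beta)}))$ therefore kills $v$. By (7.1),
$$u^{-1}\partial u=\sum_{i=1}^r\chi(x_i)\sum_{n\ge0}\bar w_i^{\,p^n}x_i^{p^n}.$$
The elements $x_i^{p^n}$ are pairwise distinct, so the right side has infinite support. The left side has finite support, because $u$ and $u^{-1}$ lie in $kH$. This contradiction proves the claim.

It follows that $u\in k[H^{(\alpha)}]$. Finally,
$$(1+N_+^H)\cap k[H^{(\alpha)}]=(1+N_+^H)^{(\alpha)}.$$
This holds by induction on $\alpha$: a termwise $p$th root of a nilpotent element with positive support is again nilpotent with positive support. Hence $u$ has height at least $\alpha$ in $1+N_+^H$, and $j$ is isotype. ∎

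## 8. Proofs of Theorem A and Corollary C

**Proof of Theorem A.** Let $k$ be an algebraic closure of $F$. Then $H$ is also a group basis of $kG$. Write $V=V(kG)$ additively.

Take $P$, $j$ and $b$ from Proposition 7.1, and use $j$ to regard
$$V=H\oplus K_H\ \subseteq\ A:=H\oplus P$$
as an isotype subgroup. The map $h+x\mapsto\rho_G(h)+b(x)$ extends $\rho_G$ to $A$. Thus both $G$ and $H$ are direct summands of $A$, and $A/H\cong P$ is totally projective.

We show that $A/G$ is also a totally projective $p$-group. Let $\pi:A\to A/G$ be the projection. For $h\in H$,
$$h=\rho_Gh-(1-\rho_H)\rho_Gh+\rho_H(1-\rho_G)h,$$
and therefore
$$\pi(h)=-\pi(1-\rho_H)\rho_Gh+\pi\rho_H(1-\rho_G)h .$$

The first term factors through $P$, because $1-\rho_H$ takes values in $K_H\subseteq P$. The second term factors through $\rho_H|_{K_G}$. By Proposition 7.1 with $G$ and $H$ interchanged, that map factors through a totally projective $p$-group $P'$.

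Hence $\pi|_H$ factors through $P\oplus P'$, and $\pi$ factors through $P\oplus P'\oplus P$. Since $\pi$ splits, $A/G$ is a direct summand of this group. So $A/G$ is a totally projective $p$-group.

Since $V$ is isotype in $A$, each $U_\alpha V$ is a subspace of $U_\alpha A$. By Lemma 4.1, $U_\alpha G$ and $U_\alpha H$ have a common complement in $U_\alpha V$, and hence in $U_\alpha A$. Theorem 3.1 now gives a subgroup $S$ with
$$A=G\oplus S=H\oplus S .$$
The subgroup $V(FG)$ of $A$ contains both $G$ and $H$. By the modular law, $C=S\cap V(FG)$ is a common complement of $G$ and $H$ in $V(FG)$. In particular,
$$G\cong V(FG)/C\cong H .$$

Finally, let $H'$ be any group, and let $\psi:FH'\to FG$ be an $F$-algebra isomorphism. If $\varepsilon$ is the augmentation of $FG$, then $h\mapsto\varepsilon(\psi h)^{-1}\psi h$ maps $H'$ isomorphically onto a group basis of $FG$. Hence $H'\cong G$. ∎

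**Proof of Corollary C.** Reduce modulo a maximal ideal of $\Omega$ containing $p$, and call the residue field $F$. After normalizing as above, we have $FG=FH$ with a common augmentation.

We claim that the kernel of $FG\to F[G/G_{p'}]$ is the ideal generated by the idempotents of augmentation zero. It is generated by such idempotents, namely
$$1-|B|^{-1}\sum_{g\in B}g\qquad(B\le G_{p'}\text{ finite}).$$
Conversely, $F[G/G_{p'}]$ is a domain modulo its nilradical, so its only idempotents are $0$ and $1$. Every idempotent of augmentation zero therefore lies in the kernel.

This description does not depend on the group basis, so $F[G/G_{p'}]\cong F[H/H_{p'}]$. Both groups are $p$-mixed, and Theorem A applies. Their torsion subgroups are the $p$-components of $G$ and $H$. ∎
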